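\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\spe}{\mathrm{sp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Failure of the Integral Hodge Conjecture for Quartic Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

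\begin{document}

\begin{abstract}
We prove that the integral Hodge conjecture fails for codimension two cycles on some smooth quartic fourfolds. These are Fano hypersurfaces with nonzero third unramified cohomology, of the smallest possible dimension and degree. They are Zariski dense in the space of quartics, and some are defined over number fields.

The obstruction is a failure of the local invariant cycle theorem over $\Z$. It occurs, with trivial monodromy, when a quartic specializes to a symmetric determinant singular along an Enriques surface. We also show that the local invariant cycle theorem holds over $\Z$ in every degree for semistable families of abelian varieties, answering a question of Arapura, Greer, and Zhang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hodge conjecture for uniruled fourfolds was established by Conte and Murre \cite{CM78} in 1978. Bloch and Srinivas \cite{BS83} later deduced it from a decomposition of the diagonal.

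\begin{theorem}[HC$_\Q$]\label{thm_CM}
Let $X$ be a smooth complex projective uniruled fourfold, for instance a hypersurface of degree at most $5$ in $\PP^5$. Then every Hodge class in $H^4(X,\Q)$ is a rational combination of classes of surfaces.
\end{theorem}

Both proofs introduce denominators. For a smooth projective variety $X$, let $Z^4(X)$ be the group of Hodge classes in $H^4(X,\Z)$ modulo algebraic classes. It is a stable birational invariant. When $X$ is rationally connected, Colliot-Th\'el\`ene and Voisin \cite[Th\'eor\`eme 1.1]{CTV12} showed that it is finite, and that
\begin{equation}\label{eqn_CTV}
Z^4(X)\cong H^3_{\mathrm{nr}}(X,\Q/\Z).
\end{equation}

\begin{question}[HC$_\Z$]\label{question}
Is $Z^4(X)=0$ for every smooth complex Fano variety $X$? Is this true at least for Fano hypersurfaces?
\end{question}

Voisin proved the vanishing for uniruled threefolds \cite{Voi06} and cubic fourfolds \cite{Voi07}, and Perry proved it for Gushel--Mukai fourfolds \cite{Per22}. Together with the Lefschetz hyperplane theorem, Voisin's results settle all Fano hypersurfaces except quartic and quintic fourfolds; see \cite{CT19}. In those two degrees the vanishing holds for the very general member, and for the Fermat member \cite{AMV19}. For curve classes, the integral Hodge conjecture holds on all Fano fourfolds \cite{HV11}, and the preprint \cite{RC26} extends this to rationally connected varieties.

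In the other direction, $Z^4$ can be nonzero for unirational varieties of dimension six \cite{CTV12} and even four \cite{Sch19}. These examples are desingularized quadric bundles. The hypersurfaces in Koll\'ar's counterexamples \cite{Kol92} are of general type. To our knowledge, no smooth complex Fano variety with $Z^4\neq0$ was known.

\subsection{Negative results}
We answer both parts of Question \ref{question} in the negative.

\begin{theorem}\label{main_thm}
There is a smooth quartic fourfold $X\subset\PP^5$ with a Hodge class $\alpha\in H^4(X,\Z)$ such that no odd multiple of $\alpha$ is algebraic. Moreover:
\begin{enumerate}
\item such quartics are dense in a nonempty Euclidean open subset of the space of all quartics, so they are Zariski dense;
\item some of them are defined over $\Qbar$.
\end{enumerate}
\end{theorem}

The class $\alpha$ is not torsion, since $H^4(X,\Z)$ is torsion-free. By the results recalled above, neither the dimension nor the degree can be lowered.

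\begin{corollary}\label{main_cor}
\begin{enumerate}
\item There are smooth quartic fourfolds with $H^3_{\mathrm{nr}}(X,\Q/\Z)\neq0$.
\item A smooth Fano $n$-fold with $Z^4\neq0$ exists if and only if $n\geq4$.
\item For every odd $k\geq 1$, some smooth hypersurface of degree $4k$ in $\PP^5$ has $Z^4\neq0$.
\end{enumerate}
\end{corollary}

\subsection{Invariant cycle theorem}
Let $\cX\to\Delta$ be a projective semistable family over a disk, with monodromy $T$. The local invariant cycle theorem (LICT$_\Q$) says that $H^k(\cX,\Q)\to H^k(X_t,\Q)^T$ is onto \cite{Cle77}. Arapura, Greer, and Zhang \cite{AGZ26} studied the integral version LICT$_\Z$. They proved it for $k=1$, and for $k=2$ when $H^1(X_t,\Q)=0$. They also found a counterexample, a family of irregular surfaces with infinite monodromy on $H^1$. Theorem \ref{main_thm} rests on a counterexample with simply connected fibers and no monodromy at all.

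\begin{theorem}\label{thm_LICT}
There is a semistable family $\cX\to\Delta$ of quartic fourfolds, with trivial monodromy on $H^*(X_t,\Z)$, such that $H^4(\cX,\Z)\to H^4(X_t,\Z)$ is not surjective.
\end{theorem}

The same authors ask whether abelian varieties satisfy LICT$_\Z$ in every degree. Here the answer is yes, by an argument independent of the rest of the paper.

\begin{theorem}\label{thm_abelian}
Let $\cA\to\Delta$ be a projective semistable family whose smooth fibers are abelian varieties. Then $H^k(\cA,\Z)\to H^k(A_t,\Z)^T$ is surjective for all $k$.
\end{theorem}

\subsection{The construction}
Let $M$ be a general symmetric $4\times4$ matrix of linear forms on $\PP^5$. The quartic $Y=\{\det M=0\}$ has transversal $A_1$ singularities along an Enriques surface $\Sigma$. The group $H_1(\Sigma,\Z)=\Z/2$ gives a class $e\in H^4(Y,\F_2)$ that vanishes on every surface in $Y$, but remains nonzero on the nearby smooth quartics
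\[
X_{G,s}=\{\det M=s^2G\}.
\]
Call an integral class on $X_{G,s}$ \emph{odd} if it pairs nontrivially with $e$. An odd class cannot stay algebraic as $s\to0$. We show that it can stay Hodge, provided the quartic form $G$ varies suitably with $s$.

Being Hodge imposes $h^{3,1}=21$ equations. These extend to $s=0$, where they become the Noether--Lefschetz equations for the double cover of $\Sigma$ branched along $G=0$. We find one divisor class on one such cover for which the $21$ equations are independent. The implicit function theorem then applies to every class in an open cone, and an open cone contains odd classes.

Several ingredients come from earlier work. Specialization to a singular variety as a test for algebraicity is due to Koll\'ar \cite{Kol92}. Non-extendable classes and Enriques surfaces are used for this purpose by Benoist--Ottem \cite{BO20} and Shen \cite{She19}, and reduction modulo $p$ by Totaro \cite{Tot13}. The open cone argument is Green's \cite[\S5]{CHM88}; Voisin \cite{Voi06} used it to prove cases of the integral Hodge conjecture. Our limit Hodge structure is modeled on Hassett's analysis of the determinantal cubic fourfold \cite{Has00}. Symmetric determinants also underlie the Brauer classes of \cite{AM72,OR24}.

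\subsection{Additional questions}
We do not know whether a smooth quintic fourfold can have $Z^4\neq0$. Our proof does not give an explicit equation for $X$, and it would be interesting to find one. We also do not know whether $Z^4(X)$ can have $3$-torsion for a quartic.

\subsection*{Outline}
Section \ref{sec_prelim} collects facts on specialization and quadric bundles. The class $e$ is constructed in Section \ref{sec_symmetroid}, and Theorem \ref{thm_LICT} is proved in Section \ref{sec_LICT}. Section \ref{sec_limit} treats the limit Hodge structure. We prove Theorem \ref{main_thm} over $\C$, together with Corollary \ref{main_cor}, in Section \ref{sec_IHC}, and over $\Qbar$ in Section \ref{sec_numberfields}. Appendix \ref{sec_abelian} contains the proof of Theorem \ref{thm_abelian}.

\section{Preliminaries}\label{sec_prelim}

For a smooth projective fourfold we identify $H^4$ with $H_4$ by Poincar\'e duality. A smooth quartic fourfold has torsion-free cohomology and no odd cohomology, and its Hodge numbers include $h^{4,0}=0$ and $h^{3,1}=21$. A superscript ${}^-$ denotes the anti-invariant part for an involution.

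\subsection{Specialization of cycles}
Let $Y\subset\PP^5$ be a hypersurface, and let $\cN$ be an open neighborhood that deformation retracts onto $Y$. For a hypersurface $W\subset\cN$, inclusion induces a map
\[
\spe_*\colon H_4(W,\Z)\to H_4(\cN,\Z)=H_4(Y,\Z).
\]
It is compatible with parallel transport in families of smooth hypersurfaces inside $\cN$. A class in $H_4(Y,\Z)$ is \emph{algebraic} if it is an integral combination of classes of surfaces in $Y$.

\begin{lemma}\label{lemma_spec}
Let $(W_s)_{s\in\Delta}$ be a holomorphic family of hypersurfaces in $\cN$ with $W_0=Y$. For all but countably many $s$, the map $\spe_*$ sends algebraic classes of $W_s$ to algebraic classes of $Y$.
\end{lemma}

\begin{proof}
The relative Hilbert scheme of two-dimensional subschemes of the fibers has countably many connected components. Each is proper over $\Delta$, so its image is a point or all of $\Delta$. Discard the countably many points that occur as images. For any other $s$, a surface $Z\subset W_s$ lies in a component that also contains a subscheme $Z_0\subset Y$. The class of the fundamental cycle in $H_4(\cN,\Z)$ is constant along the component, so $\spe_*[Z]=[Z_0]$.
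\end{proof}

\subsection{Quadric surface bundles}\label{subsec_quadric}
Let $\Sigma$ be a smooth projective surface. Let $N$ be a rank $3$ vector bundle on $\Sigma$ with an everywhere nondegenerate quadratic form $q$ valued in a line bundle $D$. Let $G\in H^0(D)$ have smooth zero divisor $\Gamma$. The quadric surface bundle
\[
\rho\colon R=\{q(y)=Gs^2\}\subset\PP(N\oplus\OO)\longrightarrow\Sigma
\]
has smooth total space, and its singular fibers are quadric cones over the points of $\Gamma$. Put $L=D^2\otimes\det N^{-1}$. The determinant of $q$ identifies $L^2$ with $D$, and the discriminant double cover of $R$ is
\[
\pi\colon S=\{\zeta^2=G\}\subset L\longrightarrow\Sigma .
\]
The reflection $\sigma\colon s\mapsto-s$ of $R$ exchanges the two rulings of each smooth fiber, so it induces the covering involution of $S$. The following is well known.

\begin{lemma}\label{lemma_quadric}
There is an isomorphism of Hodge structures $H^2(S,\Q)^-(-1)\cong H^4(R,\Q)^-$, which is locally constant as $G$ varies.
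\end{lemma}

\begin{proof}
The variety $V$ of lines in the fibers of $\rho$ is a smooth $\PP^1$-bundle over $S$; see \cite[\S3]{HVV11}. Let $\eta=-\frac12K_{V/S}$. Pull back a class from $S$ to $V$, multiply by $\eta$, and apply the correspondence given by the universal line. This defines a $\sigma$-equivariant morphism $H^2(S,\Q)(-1)\to H^4(R,\Q)$, and the construction works in families.

The morphism comes from a map of complexes $\pi_*\Q[-2]\to R\rho_*\Q$ on $\Sigma$. Over a point of $\Sigma\smallsetminus\Gamma$, this map sends the difference of the two points of $S$ to the difference of the two rulings. Over a point of $\Gamma$, both stalks have zero anti-invariant part. Hence it is a quasi-isomorphism on anti-invariant parts.
\end{proof}

\section{The quartic symmetroid}\label{sec_symmetroid}

\subsection{Geometry}
In the $\PP^9$ of symmetric $4\times4$ matrices, the loci of rank $3$, $2$ and $1$ have codimension $1$, $3$ and $6$. Choose a linear $\PP^5\subset\PP^9$, defined over $\Q$, that misses the last locus and is transverse to the other two. It corresponds to a symmetric matrix $M$ of linear forms. Set
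\[
Y=\{\det M=0\},\qquad \Sigma=\{\operatorname{rank}M=2\}.
\]
Then $\Sigma$ is a smooth surface and $Y\smallsetminus\Sigma$ is smooth. Near a point of $\Sigma$ we can split off an invertible $2\times2$ block of $M$. This gives analytic coordinates $(y_1,y_2,y_3,z_1,z_2)$ on $\PP^5$, and a trivialization of $\OO(4)$, in which
\begin{equation}\label{eqn_local}
\det M=q(y):=y_1y_3-y_2^2,\qquad \Sigma=\{y=0\}.
\end{equation}
Let $h$ be the hyperplane class. The next lemma is classical; cf.\ \cite{Cos83}.

\begin{lemma}\label{lemma_Enriques}
The surface $\Sigma$ is an Enriques surface with $h^2=10$. The restriction map $H^0(\PP^5,\OO(4))\to H^0(\Sigma,4h)$ is surjective.
\end{lemma}

\begin{proof}
A quadratic form of rank $2$ is a product of two non-proportional linear forms. Ordering the factors gives an \'etale double cover of $\Sigma$. This cover is cut out in $\PP^3\times\PP^3$ by four equations of bidegree $(1,1)$, so it is a K3 surface. The pullback of $h$ is $\OO(1,1)$, which has square $20$ on it.

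The $3\times 3$ minors of $M$ define $\Sigma$ in the expected codimension, so by \cite{Joz78} there is a resolution
\[
0\to\OO(-5)^{6}\to\OO(-4)^{15}\to\OO(-3)^{10}\to I_\Sigma\to0 .
\]
Therefore $H^1(I_\Sigma(4))=0$.
\end{proof}

Consider
\[
Y'=\{(x,v)\in\PP^5\times\PP^3: M(x)v=0\}.
\]
In the coordinates \eqref{eqn_local}, the map $Y'\to Y$ is the minimal resolution of an $A_1$ singularity times $\C^2$. Thus $Y'$ is smooth, and it is the blow-up of $Y$ along $\Sigma$. The exceptional divisor $E$ is the projectivization of the rank $2$ bundle $\ker M|_\Sigma$.

\begin{lemma}\label{lemma_H3}
We have $H_3(Y',\Z)=H_3(\Sigma,\Z)=0$ and $H_3(E,\Z)=\Z/2$.
\end{lemma}

\begin{proof}
The fourfold $Y'$ is a complete intersection of four ample divisors in $\PP^5\times\PP^3$, so $H_3(Y',\Z)=0$ by the Lefschetz theorem. Next, $H_3(\Sigma,\Z)=H^1(\Sigma,\Z)=0$. The projective bundle formula gives $H_3(E,\Z)=H_3(\Sigma,\Z)\oplus H_1(\Sigma,\Z)=\Z/2$.
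\end{proof}

\subsection{A class that vanishes on all surfaces}

\begin{proposition}\label{prop_e}
There is a nonzero class $e\in H^4(Y,\F_2)$ whose pullbacks to $Y'$ and to $\Sigma$ are zero. It vanishes on every algebraic class in $H_4(Y,\Z)$.
\end{proposition}

\begin{proof}
The space $Y$ is obtained by gluing $Y'$ to $\Sigma$ along $E\to\Sigma$. Its Mayer--Vietoris sequence contains
\[
H_4(Y,\Z)\xrightarrow{\ \partial\ }H_3(E,\Z)\to H_3(Y',\Z)\oplus H_3(\Sigma,\Z).
\]
By Lemma \ref{lemma_H3}, $\partial$ is a surjection onto $\Z/2$. Choose $e'\in H^3(E,\F_2)$ that is nonzero on $H_3(E,\Z)$, and let $e$ be its Mayer--Vietoris coboundary. Then $e$ pulls back to zero on $Y'$ and $\Sigma$. Since $\langle e,\gamma\rangle=\langle e',\partial\gamma\rangle$, we have $e\neq0$. Finally, an irreducible surface in $Y$ is either $\Sigma$ or the birational image of a surface in $Y'$.
\end{proof}

Fix a neighborhood $\cN$ of $Y$ as in Section \ref{sec_prelim}, and regard $e$ as a class on $\cN$. We call a quartic form $G$ \emph{admissible} if $G|_\Sigma$ has a smooth zero divisor $\Gamma$.

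\begin{proposition}\label{prop_survives}
Let $G$ be admissible, and let $W_t=\{\det M=tG\}$. For small $t\neq0$, the restriction of $e$ to $W_t$ is nonzero.
\end{proposition}

\begin{proof}
We compute the nearby cycle sheaves $R^b\psi\,\F_2$ on $Y$. The family is smooth along $Y\smallsetminus\Sigma$. At a point of $\Sigma\smallsetminus\Gamma$, rescaling $y$ turns it into $q(y)=t$, so the Milnor fiber is a homotopy $2$-sphere. At a point of $\Gamma$ we can take $z_1=G$, and the equation becomes $q(y)=tz_1$. The Milnor fiber is then contracted by $(y,z_1,z_2)\mapsto(ry,r^2z_1,rz_2)$, $0\leq r\leq1$.

Hence $R^0\psi\,\F_2=\F_2$. The only other nonzero sheaf is $R^2\psi\,\F_2$, which is a rank one $\F_2$-local system on $\Sigma\smallsetminus\Gamma$, necessarily constant, extended by zero. The nearby cycle spectral sequence gives an exact sequence
\[
H^1_c(\Sigma\smallsetminus\Gamma,\F_2)\to H^4(Y,\F_2)\to H^4(W_t,\F_2).
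\]
The first group is zero because $\Sigma\smallsetminus\Gamma$ is a smooth affine surface.
\end{proof}

\begin{remark}\normalfont
For a $3\times3$ matrix, $\Sigma$ is the Veronese surface. It is simply connected, and no class $e$ arises. This is consistent with Voisin's theorem on cubic fourfolds.
\end{remark}

\section{Failure of the local invariant cycle theorem over $\Z$}\label{sec_LICT}

Let $B\subset H^0(\PP^5,\OO(4))$ be a small ball of admissible forms, and let $\Delta$ be a small disk. We shrink $B$ around its center, and $\Delta$ around $0$, whenever needed. For $(G,s)\in B\times\Delta$, put
\[
X_{G,s}=\{\det M=s^2G\}\subset\cN .
\]
The quadratic part of $\det M$ along $\Sigma$ is a nondegenerate form $q$ on $N=N_{\Sigma/\PP^5}$ with values in $\OO(4h)$. Let $R_G$ and $S_G$ be the quadric bundle and double cover attached to $G|_\Sigma$ in Section \ref{subsec_quadric}. Since $\det N=K_\Sigma+6h$, the line bundle $L$ of that section is
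\[
L=2h-K_\Sigma .
\]

\begin{lemma}\label{lemma_semistable}
Let $\cX\to B\times\Delta$ be the blow-up of the total space of the $X_{G,s}$ along $\Sigma\times B\times\{0\}$. Locally on $\cX$, this map is either smooth or of the form $(G,x_1,\dots,x_5)\mapsto(G,x_1x_2)$. The fibers with $s\neq0$ are smooth, and the fiber over $(G,0)$ is $Y'\cup_ER_G$.
\end{lemma}

\begin{proof}
The map is smooth near the points of $Y\smallsetminus\Sigma$. Near $\Sigma$ we blow up the ideal $(y,s)$ on $q(y)=s^2G(y,z)$. In the chart $y=sy'$, the equation is $q(y')=G(sy',z)$. At $s=0$ this defines an open part of the smooth variety $R_G$, so the map is smooth there.

In the chart $y=y_1(1,y_2',y_3')$, $s=y_1s'$, the equation is $q(1,y_2',y_3')=s'^2G$. The conic $q=0$ is smooth. Thus along $E=\{y_1=s'=0\}$, the functions $y_1,s'$ are part of a coordinate system relative to $B$, and $s=y_1s'$. The other two charts are treated in the same way. Smoothness for small $s\neq0$ follows by properness.
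\end{proof}

For fixed $G$ we obtain a semistable family $\cX_G\to\Delta$. Its monodromy is unipotent. Since the central fiber has only two components, the weight spectral sequence \cite{Ste76} shows that the limit mixed Hodge structure on $H^4$ has weights $3$, $4$ and $5$. The outer two graded pieces are subquotients of $H^3(E,\Q)$, which is zero by Lemma \ref{lemma_H3}. So the limit is pure and the monodromy is trivial.

The groups $H^4(X_{G,s},\Z)$ therefore form a constant local system on $B\times\Delta^*$, with fiber a lattice $\Lambda$. Define
\[
\epsilon\colon\Lambda\to\F_2,\qquad\epsilon(\alpha)=\langle e,\spe_*\alpha\rangle .
\]
As $H^4(X_{G,s},\F_2)=\operatorname{Hom}(\Lambda,\F_2)$, Proposition \ref{prop_survives} says that $\epsilon\neq0$. We call $\alpha$ \emph{odd} if $\epsilon(\alpha)=1$. Theorem \ref{thm_LICT} follows from the next statement.

\begin{proposition}
No odd class lies in the image of $H^4(\cX_G,\Z)\to\Lambda$.
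\end{proposition}

\begin{proof}
Let $a\in H^4(\cX_G,\Z)$, and pull back $e$ along $\cX_G\to\cN$. The cycles $X_{G,s}$ and $Y'+R_G$ are homologous in $\cX_G$, so
\[
\epsilon(a|_{X_{G,s}})=\langle e\cup a,[Y']\rangle+\langle e\cup a,[R_G]\rangle .
\]
The class $e$ is zero on $Y'$. It is also zero on $R_G$, which maps to $\Sigma$.
\end{proof}

\section{Hodge classes on the boundary}\label{sec_limit}

\subsection{The limit Hodge structure}
Since the monodromy is trivial, the nilpotent orbit theorem \cite[Theorem 4.12]{Sch73} extends the Hodge bundles to holomorphic subbundles $\cF^p$ of the trivial bundle with fiber $\Lambda_\C$ on $B\times\Delta$. Their fibers at $(G,0)$ give the limit Hodge structure of $\cX_G$, which is pure of weight $4$. The quotient $\Lambda_\C/\cF^2$ has rank $21$.

On $\Sigma$, Riemann--Roch and Kodaira vanishing give
\begin{equation}\label{eqn_RR}
h^0(L)=h^0(K_\Sigma+L)=21,\qquad h^0(2L)=81 .
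\end{equation}
Since $H^2(\OO_\Sigma)=0$, the group $H^2(\OO_{S_G})=H^2(\Sigma,L^{-1})$ is anti-invariant and has dimension $21$.

\begin{proposition}\label{prop_limit}
There is a map $j\colon H^2(S_G,\Q)^-\to\Lambda_\Q$, constant in $G\in B$, which is an injective morphism of Hodge structures of type $(1,1)$ to the limit at $(G,0)$. It induces an isomorphism
\[
H^2(\OO_{S_G})\xrightarrow{\ \sim\ }\Lambda_\C/\cF^2_{(G,0)} .
\]
\end{proposition}

\begin{proof}
Because $H^3(E,\Q)=0$, we have
\[
H^4(Y'\cup_ER_G,\Q)=\ker\big(H^4(Y',\Q)\oplus H^4(R_G,\Q)\to H^4(E,\Q)\big).
\]
The reflection $\sigma$ fixes $E\subset R_G$ pointwise, so anti-invariant classes restrict to zero on $E$. Thus $u\mapsto(0,u)$ embeds $H^4(R_G,\Q)^-$ in this kernel.

Compose with the specialization map to $\Lambda_\Q$. This is a morphism of Hodge structures to the limit \cite{Cle77}, and it is constant in $G$ by the local form in Lemma \ref{lemma_semistable}. The composite preserves intersection numbers. The intersection form on $H^4(R_G,\Q)^-$ is nondegenerate, so the composite is injective. Lemma \ref{lemma_quadric} now gives $j$. The induced map $H^{0,2}\to H^{1,3}$ is an injection between spaces of dimension $21$.
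\end{proof}

\subsection{A Noether--Lefschetz locus of maximal codimension}
A quartic form $G'$ gives a first order deformation $\zeta^2=G+\varepsilon G'$ of $S_G$. Let $\kappa(G')\in H^1(T_{S_G})$ be its Kodaira--Spencer class.

\begin{proposition}\label{prop_Green}
There are an admissible form $G_0$ and a Hodge class $\lambda\in H^2(S_{G_0},\Q)^-$ such that the map
\[
H^0(\PP^5,\OO(4))\to H^2(\OO_{S_{G_0}}),\qquad G'\mapsto\kappa(G')\cup\lambda
\]
is surjective.
\end{proposition}

\begin{proof}
First, $L$ is globally generated. Indeed, any point of $\Sigma$ lies on a smooth hyperplane section $C$. This curve has genus $6$ and $\deg L|_C=20$, so $L|_C$ is globally generated. Its sections lift to $\Sigma$, because $H^1(L-h)=0$ by Kodaira vanishing.

Three general sections of $L$ therefore define a finite morphism $\Sigma\to\PP^2$, and the preimage of a general conic is smooth. After a change of basis, we get independent sections $u,v,w\in H^0(L)$ with no common zero such that $u^2+vw$ has a smooth zero divisor. By Lemma \ref{lemma_Enriques}, $u^2+vw$ is the restriction of a quartic form $G_0$. Write $S=S_{G_0}$, and consider
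\[
\varphi=\begin{pmatrix}u&v\\w&-u\end{pmatrix}\colon\OO_\Sigma^2\to L^{\oplus 2},\qquad\varphi^2=G_0\cdot I .
\]
Let $\zeta$ act through $\varphi$, as in the spectral construction of \cite{BNR89}. This makes $\OO_\Sigma^2$ a module over $\pi_*\OO_S$. The module is locally cyclic because $\varphi$ is nowhere scalar. Hence it is $\pi_*\cP$ for a line bundle $\cP$ on $S$.

Define
\[
\mu\colon H^0(\Sigma,2L)\to H^2(\OO_S),\qquad \mu(G')=\kappa(G')\cup c_1(\cP).
\]
If $\mu(G')=0$, then $\cP$ extends to a line bundle on the deformation $\zeta^2=G_0+\varepsilon G'$ \cite[Theorem 3.3.11]{Ser06}. Its direct image is a first order deformation of $\OO_\Sigma^2$, which is trivial since $H^1(\OO_\Sigma)=0$. The action of $\zeta$ is then given by $\varphi+\varepsilon\varphi'$, where $\varphi'$ has entries in $H^0(L)$ and
\[
(\varphi+\varepsilon\varphi')^2=(G_0+\varepsilon G')\cdot I .
\]
Taking traces gives $G'=\operatorname{tr}(\varphi\varphi')$. We conclude that
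\[
\ker\mu\subset uH^0(L)+vH^0(L)+wH^0(L).
\]
The three Koszul relations among $u,v,w$ are independent, so the right side has dimension at most $3\cdot21-3=60$. By \eqref{eqn_RR}, $\mu$ has rank at least $81-60=21$, so it is surjective.

Put $\lambda=c_1(\cP)-\sigma^*c_1(\cP)$. The class $\kappa(G')$ is $\sigma$-invariant, and $\sigma$ acts by $-1$ on $H^2(\OO_S)$. Thus $\kappa(G')\cup\lambda=2\mu(G')$. Lemma \ref{lemma_Enriques} finishes the proof.
\end{proof}

\section{Failure of the integral Hodge conjecture}\label{sec_IHC}

Center the ball $B$ at $G_0$, and put $\alpha_0=j(\lambda)\in\Lambda_\Q$. Trivialize the bundle $\Lambda_\C/\cF^2$ and consider the holomorphic map
\[
\Phi\colon B\times\Delta\times\Lambda_\C\to\C^{21},\qquad\Phi(G,s,\alpha)=\alpha\bmod\cF^2_{(G,s)} .
\]
It is linear in $\alpha$. For $s\neq0$, a real class $\alpha$ has type $(2,2)$ on $X_{G,s}$ exactly when $\Phi(G,s,\alpha)=0$.

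By Proposition \ref{prop_limit}, $\Phi(G,0,\alpha_0)$ is the image of the flat class $\lambda$ in $H^2(\OO_{S_G})$. This vanishes at $G_0$. By Griffiths' formula \cite[\S5.3]{Voi03}, its derivative at $G_0$ is $G'\mapsto\pm\kappa(G')\cup\lambda$, which is surjective by Proposition \ref{prop_Green}.

We may therefore replace $B$ by a product neighborhood $B'\times B''$ of $G_0$, with $\dim B'=21$, and apply the implicit function theorem. After shrinking, there are a neighborhood $\Omega$ of $\alpha_0$ in $\Lambda_\C$ and a holomorphic map
\[
\beta\colon B''\times\Delta\times\Omega\to B'
\]
whose graph is the zero set of $\Phi$ in $B\times\Delta\times\Omega$.

The odd classes form a coset of a sublattice of index two. Hence the vectors $\alpha/m$, with $\alpha$ odd and $m\geq1$ an integer, are dense in $\Lambda_\R$. In particular, some of them lie in $\Omega$.

\begin{theorem}\label{thm_arc}
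Let $\alpha\in\Lambda$ be odd with $\alpha/m\in\Omega$, and let $b\in B''$. Put
\[
G(s)=\big(\beta(b,s,\alpha/m),\,b\big)\in B,\qquad W_s=\{\det M=s^2G(s)\}.
\]
Then $\alpha$ is a Hodge class on the smooth quartic $W_s$ for every $s\in\Delta^*$. For all but countably many $s$, no odd multiple of $\alpha$ is algebraic on $W_s$.
\end{theorem}

\begin{proof}
By construction $\Phi(G(s),s,\alpha)=0$, which is the first assertion. The family $(W_s)$ is holomorphic on all of $\Delta$, and $W_0=Y$. By Lemma \ref{lemma_spec} and Proposition \ref{prop_e}, for all but countably many $s$ the map $\epsilon$ vanishes on every algebraic class of $W_s$. But $\epsilon(k\alpha)=1$ for odd $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}, except for part \textup{(2)}]
Existence is Theorem \ref{thm_arc}. For density, let $J$ be the zero set of $\Phi$ in $B\times\Delta^*\times\Lambda_\R$. It is the total space of the real vector bundle of $(2,2)$-classes, so $J\to B\times\Delta^*$ is an open map. The map $(G,s)\mapsto X_{G,s}$ from $B\times\Delta^*$ to the space of quartics is open as well.

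The nonempty open subset of $J$ lying over $\Omega$ is the graph of $\beta$ on $B''\times\Delta^*\times(\Omega\cap\Lambda_\R)$. The points supplied by Theorem \ref{thm_arc} are dense in this graph. Their images are therefore dense in a nonempty open set of quartics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cor}]
Let $(X,\alpha)$ be as in Theorem \ref{main_thm}. Part (1) follows from \eqref{eqn_CTV}. For (2), the pullback of $\alpha$ to $X\times\PP^{n-4}$ is not algebraic, since it restricts to $\alpha$ on $X\times\{\mathrm{pt}\}$. The vanishing for $n=3$ is \cite{Voi06}, and for $n\leq2$ it is trivial.

For (3), let $\phi\colon\PP^5\to\PP^5$ be the map $[x_i]\mapsto[x_i^k]$ followed by a general projective transformation. By Kleiman transversality, $\phi^{-1}(X)$ is a smooth hypersurface of degree $4k$. The Hodge class $\phi^*\alpha$ is not algebraic, because $\phi_*\phi^*\alpha=k^5\alpha$ is not.
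\end{proof}

\section{Examples over number fields}\label{sec_numberfields}

In this section we prove Theorem \ref{main_thm}(2). Let $\mathcal W\to\PP^{125}$ be the universal quartic over $\Qbar$. By proper base change, there are an affine \'etale neighborhood $(U,u_0)$ of the point $[Y]$ and a class
\[
\tilde e\in H^4_{\text{\'et}}(\mathcal W_U,\F_2)
\]
that restricts to $e$ on $W_{u_0}=Y$. On complex fibers close to $u_0$, it agrees with the restriction of $e$ from $\cN$. We now call an integral class on any smooth fiber $W_u$ odd if it pairs nontrivially with $\tilde e$.

\begin{lemma}\label{lemma_curve}
There is an irreducible curve $C\subset U$ through $u_0$, defined over $\Qbar$, such that for all but finitely many $u\in C(\Qbar)$ the quartic $W_u$ is smooth and has an odd Hodge class.
\end{lemma}

\begin{proof}
Lift a small part of the arc of Theorem \ref{thm_arc} to $U(\C)$. By Theorem \ref{thm_CM}, for each $s\neq0$ there are $r\geq1$ and two-dimensional subschemes $Z_1,Z_2\subset W_s$ with $r\alpha=[Z_1]-[Z_2]$.

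Consider the relative Hilbert scheme of pairs $(Z_1,Z_2)$ in the smooth fibers of $\mathcal W_U$. For fixed $r$, the condition that $[Z_1]-[Z_2]$ be $r$ times an odd class is locally constant on its complex points. The condition thus defines a union of connected components, each of finite type and defined over $\Qbar$.

There are countably many such components as $r$ varies. So one of them has a constructible image $V\subset U$ containing uncountably many points of the arc. The Zariski closure of $V$ then contains the whole arc, including $u_0$. Since $u_0\notin V$, we can choose a curve $C$ through $u_0$ with generic point in $V$.
\end{proof}

The data $U$, $u_0$, $\tilde e$, $\Sigma$ and $Y'\to Y$ spread out over a finitely generated subring of $\Qbar$. We may assume that over this ring $Y'\to Y$ is an isomorphism outside $\Sigma$, and that $\tilde e$ pulls back to zero on $Y'$ and $\Sigma$. Choose a valuation ring $O$ of $\Qbar$ that contains this subring and has residue field $\overline{\F}_p$, with $p$ odd. As in Proposition \ref{prop_e}, $\tilde e$ vanishes on every surface in $Y_{\overline{\F}_p}$.

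In the $p$-adic topology, $u_0$ is not an isolated point of $C(\Qbar)$. Hence we can choose $u\in C(\Qbar)$ that satisfies the conclusion of Lemma \ref{lemma_curve}, extends to an $O$-point of $U$, and has the same reduction as $u_0$.

Let $Z\subset W_u$ be a surface defined over $\Qbar$. Its closure is flat over $O$, with special fiber $Z_p\subset Y_{\overline{\F}_p}$. The trace map for a flat proper family commutes with base change \cite[XVIII, Th\'eor\`eme 2.9]{SGA4}, so
\[
\langle\tilde e,[Z]\rangle=\langle\tilde e,[Z_p]\rangle=0 .
\]
The Hilbert scheme of $W_u$ is defined over $\Qbar$, so every complex surface in $W_u$ is homologous to a cycle defined over $\Qbar$. Therefore no odd class on $W_u$ is algebraic. As $W_u$ has an odd Hodge class, the proof of Theorem \ref{main_thm} is complete.\qed

\appendix

\section{Invariant cycle theorem for abelian varieties}\label{sec_abelian}

We prove Theorem \ref{thm_abelian}. Recall that $H^*(A_t,\Z)=\bigwedge^*H^1(A_t,\Z)$, and that $(T-I)^2=0$ on $H^1$. The image of $H^*(\cA,\Z)$ is a subring, so the theorem follows from the two lemmas below. The first adapts the classical standard tableau basis of $SL_2$-covariants.

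\begin{lemma}
Let $H$ be a free abelian group of finite rank, and let $T$ be an automorphism with $(T-I)^2=0$. Then the ring $(\bigwedge^*H)^T$ is generated in degrees $1$ and $2$.
\end{lemma}

\begin{proof}
Put the map $H/\ker(T-I)\to\ker(T-I)$ induced by $T-I$ in Smith normal form. This gives a basis $\{x_i,y_i,z_l\}$ of $H$ in which the $x_i$ and $z_l$ are invariant and
\[
Ty_i=y_i+d_ix_i,\qquad 0<d_1\mid d_2\mid\cdots .
\]
Grade $\bigwedge^*H$ by the degree in each $V_i=\Z x_i\oplus\Z y_i$ and in each $z_l$. Every graded piece is $T$-stable. It is a product of some of the invariants $z_l$ and $x_i\wedge y_i$ with a tensor product of distinct $V_i$. After renumbering, it suffices to treat $P=V_1\otimes\dots\otimes V_n$.

For $i<j$, the element
\[
b_{ij}=x_i\wedge y_j-(d_j/d_i)\,y_i\wedge x_j
\]
is integral and invariant. The monomial basis of $P$ is indexed by words of length $n$ in the letters $x,y$. Call a word \emph{standard} if no initial segment has more $y$'s than $x$'s. There are $\binom n{\lfloor n/2\rfloor}$ standard words.

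In a standard word $w$, match each $y$ with a different earlier $x$. Let $p_w$ be the product of the $b_{ij}$ over the matched pairs and the $x_i$ over the unmatched positions. Then $p_w$ is $\pm w$ plus a combination of words in which the sum of the positions of the $y$'s is smaller. By triangularity, the $p_w$ span a direct summand of $P$ of rank $\binom n{\lfloor n/2\rfloor}$.

On the other hand, $P_\Q$ is the $n$th tensor power of the standard representation of $SL_2$, with $T$ acting as a nontrivial unipotent element. The rank of $P^T$ is the number of irreducible summands, which is also $\binom n{\lfloor n/2\rfloor}$. So the $p_w$ span $P^T$.
\end{proof}

The case $k=1$ of the next lemma is proved in \cite{AGZ26}, and the torsion-freeness used below is taken from their argument for $H^2$.

\begin{lemma}
The map $H^k(\cA,\Z)\to H^k(A_t,\Z)^T$ is surjective for $k=1,2$.
\end{lemma}

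\begin{proof}
Let $n=\dim A_t$, let $\cA^*=\cA\smallsetminus A_0$, and let $K$ be the image of $H^k(\cA,\Z)$ in $H^k(\cA^*,\Z)$. The quotient by $K$ embeds in
\[
H^{k+1}(\cA,\cA^*;\Z)\cong H_{2n+1-k}(A_0,\Z).
\]
This group is torsion-free for $k=1,2$, because $H_{2n}(A_0,\Z)$ and $H^{2n}(A_0,\Z)$ are free on the components of $A_0$. So an integral class lies in $K$ as soon as it lies in $K_\Q$.

Shrink $\Delta$ and choose a section through a smooth point of $A_0$. This defines a fiberwise inversion $\iota$ of $\cA^*$. The graphs of $\iota$ on the fibers are singled out by algebraic conditions in a relative Hilbert scheme, so $\iota$ is bimeromorphic on $\cA$. Pulling back and pushing forward through a resolution of its graph shows that $\iota^*K_\Q=K_\Q$.

Let $\alpha\in H^k(A_t,\Z)^T$. By LICT$_\Q$ it has a lift $a\in K_\Q$. After averaging, we may assume that $\iota^*a=(-1)^ka$.

Take a basis of $H_{k-1}(A_t,\Z)^T$, and attach to each basis element $v$ a $k$-cycle $c_v$ in $\cA^*$ over a circle $|t|=\mathrm{const}$. For $k=1$, it is the zero section. For $k=2$, it is the torus swept out by the one-parameter subgroups of class $v$. In both cases $\iota_*c_v=(-1)^{k-1}c_v$, so $\langle a,c_v\rangle=0$.

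Now use the Wang sequence
\[
0\to H^{k-1}(A_t,\Z)_T\to H^k(\cA^*,\Z)\to H^k(A_t,\Z)^T\to0 .
\]
The image of $u\in H^{k-1}(A_t,\Z)$ takes the value $\pm\langle u,v\rangle$ on $c_v$. The invariants form a direct summand of $H_{k-1}(A_t,\Z)$. We can therefore adjust an integral lift $\tilde\alpha$ of $\alpha$ so that it vanishes on every $c_v$.

Then $\tilde\alpha-a$ lies in $H^{k-1}(A_t,\Q)_T$, the dual of $H_{k-1}(A_t,\Q)^T$, and it vanishes on a basis. So $\tilde\alpha=a$ rationally, and hence $\tilde\alpha\in K$.
\end{proof}

\end{document}
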